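# Growth of Harmonic Functions on Affine Algebraic Varieties

Claude

*Autonomous unpublished manuscript*

## 1. Background and statement of results.

This paper concerns harmonic functions of polynomial growth on a complex algebraic variety $X\subset\mathbb C^N$ of pure dimension $n\ge2$, with the metric induced by $\mathbb C^N$. A harmonic function on $X$ will mean a real-valued harmonic function on the regular part that is bounded on bounded sets. Let $B_r=\{|z|<r\}$ and $M(r)=\sup_{X\cap B_r}|u|$, and set

$$\mathcal H_{d,\beta}=\{u\text{ harmonic on }X:\ M(r)=O(r^d(\log r)^\beta)\text{ as }r\to\infty\},\qquad \mathcal H_d=\mathcal H_{d,0}.\tag{1.1}$$

We will determine the dimension of every $\mathcal H_{d,\beta}$, and the leading term at infinity of every harmonic function of polynomial growth. No assumption is made on the singularities of $X$, either in $\mathbb C^N$ or at infinity.

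The study of the spaces $\mathcal H_d$ goes back to Yau's conjecture that they are finite dimensional on manifolds of nonnegative Ricci curvature, which was proved in [CM1]. For minimal submanifolds of Euclidean volume growth, such as affine varieties, finite dimensionality and upper bounds are proved in [CM2] and [L]. Exact dimensions are known for asymptotically conical manifolds with smooth cross-section [LM]. Under Ricci curvature assumptions, [Di] and [H] relate $\mathcal H_d$ to the spectra of cones at infinity. These results do not give the dimension for a general affine variety, whose tangent cone at infinity can be singular, reducible and nonreduced.

The closest earlier results are two recent ones. In [HA] the dimension of $\mathcal H_{0,1}$ is computed in terms of first Betti numbers, for smooth varieties and certain singular ones. In [Mo], Mosca proves a logarithmic modulus of continuity for harmonic functions at an isolated singular point, and finds the optimal exponent for the surfaces $A_k$. He slices the variety into curves and uses the logarithmic resistance of the necks in the slices, and we will do the same. Necks also produce small eigenvalues in degenerating families [DY][C], and their description by weighted graphs appears in [B].

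The statement of our theorem involves a cone and a family of weighted graphs, which we now define. Choose unitary coordinates $z=(x,z')$, with $x\in\mathbb C^n$, such that $|z|\le C(1+|x|)$ on $X$. There is a nonconstant squarefree polynomial $D(x)$ such that $X^\circ=X\cap\{D\ne0\}$ is smooth and is an $m$-sheeted covering of $\{D\neq0\}$. Write $x=(\zeta,w)$ with $w\in\mathbb C$. After a unitary change of $x$ we may assume that $D$ is monic in $w$ of degree $p=\deg D$. Let $\delta(\zeta)$ be its discriminant in $w$. A subscript $\infty$ on a polynomial denotes its homogeneous part of top degree. We write $X_r=r^{-1}X^\circ$ and $u_r(z)=u(rz)$.

**The cone.** If $D_\infty(x)\ne0$, the ray $r\mapsto rx$ has $m$ lifts to $X^\circ$ for large $r$. The germs of these lifts at $r=\infty$ form an $m$-sheeted covering $X_\infty$ of $\{D_\infty\neq0\}$. Sending a lift $\gamma$ to $\gamma(r)/r$ identifies any compact subset of $X_\infty$ with a subset of $X_r$ once $r$ is large.

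The limit $z=\lim\gamma(r)/r$ is a holomorphic immersion of $X_\infty$ into $\mathbb C^N$. With the induced metric, $X_\infty$ is a cone over $\Lambda=\{|z|=1\}$. It need not be connected, and it may cover the usual tangent cone several times.

For $\alpha\ge0$, let $W_\alpha$ be the space of functions $|z|^\alpha\varphi$, where $\varphi$ belongs to the eigenspace of the Friedrichs Laplacian of $\Lambda$ for the eigenvalue $\alpha(\alpha+2n-2)$. We give $W_\alpha$ the inner product of $L^2(\Lambda)$. It is finite dimensional, and it is nonzero only for $\alpha$ in a discrete set $\mathcal A$.

**The graphs.** Fix $\zeta$ with $\delta_\infty(\zeta)\neq0$, and let $b_1^r,\dots,b_p^r$ be the roots of $w\mapsto D(r\zeta,rw)$. There are rational numbers $q_{ij}\ge0$ with $|b_i^r-b_j^r|\asymp r^{-q_{ij}}$.

A set $I$ of at least two indices is a *cluster* if its depth $q_I=\min_{i\neq j\in I}q_{ij}$ is positive and $q_{ij}<q_I$ whenever $i\in I$ and $j\notin I$. Let $q_I'$ be the depth of the smallest cluster properly containing $I$, or $0$ if there is none. Let $b_I$ be the mean of the $b_i^r$ with $i\in I$. For $R$ large, and then $r$ large, the annuli

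$$A_I=\{w:\ Rr^{-q_I}<|w-b_I|<R^{-1}r^{-q_I'}\}\tag{1.2}$$

are disjoint and contain no roots. This way of grouping Puiseux roots is due to Kuo and Lu [KL]. The corresponding wedges, on which a function behaves like a monomial, are used for oscillatory integrals in [PS] and [G].

Take a small disc about each root $b$ of $D_\infty(\zeta,\cdot)$, and consider the part of $X_r$ lying over these discs, with $\zeta$ fixed. Its components over the annuli $A_I$ are the edges of a graph, and the components of what remains are the vertices. An edge $e$ that covers $A_I$ with degree $k_e$ is given the weight

$$c_e=\frac{k_e}{q_I-q_I'}.\tag{1.3}$$

The vertices that reach the boundary of a disc are called *terminals*. They correspond to the components of $X_\infty$ over the punctured discs. For functions $f,g$ on the terminals of a connected component $\Gamma$ of the graph, put

$$\mathcal E(f,g)=\sum_{e=vv'}c_e(f_v-f_{v'})(g_v-g_{v'}),\tag{1.4}$$

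where $f$ and $g$ are extended to the other vertices so as to minimize $\mathcal E(f,f)$ and $\mathcal E(g,g)$. Once $f$ is extended in this way, the sum does not depend on how $g$ is extended.

The pairs $(\zeta,\Gamma)$ form a finite covering $\mathcal N$ of $\{\delta_\infty\ne0\}$. We will see in section 2 that, as $w\to b$, the position $z$ has the same limit at all terminals of $\Gamma$. This limit immerses $\mathcal N$ in $\mathbb C^N$ as a cone of complex dimension $n-1$, and we give $\mathcal N$ the induced volume. We will also see that elements of $W_\alpha$ have limits at the terminals for almost every $\zeta$. So there is a nonnegative symmetric operator $L_\alpha$ on $W_\alpha$ defined by

$$\langle L_\alpha h,h'\rangle=2\pi\int_{\mathcal N\cap B_1}\mathcal E(h,h').\tag{1.5}$$

**Theorem 1.1.** Let $X\subset\mathbb C^N$ be any algebraic variety of pure dimension $n\geq2$.

**a)** Suppose $u\ne0$ is harmonic on $X$ and has polynomial growth. Then there are $\alpha\in\mathcal A$, $\lambda\ge0$, and a nonzero $h\in W_\alpha$ with $L_\alpha h=\lambda h$, such that as $r\to\infty$

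$$M(r)\asymp r^\alpha(\log r)^\lambda,\qquad \frac{u_r}{r^\alpha(\log r)^\lambda}\longrightarrow h.\tag{1.6}$$

The convergence is uniform on compact subsets of $X_\infty$.

**b)** Every nonzero eigenvector of every $L_\alpha$ arises in this way.

**c)** For all $d\geq0$ and $\beta\in\mathbb R$,

$$\dim\mathcal H_{d,\beta}=\sum_{\alpha<d}\dim W_\alpha+\sum_{\lambda\le\beta}\dim\ker(L_d-\lambda).\tag{1.7}$$

In particular, $\dim\mathcal H_d=\sum_{\alpha<d}\dim W_\alpha+\dim\ker L_d$.

The space $W_0$ consists of the locally constant functions. Hence the harmonic functions that are $O(r^\epsilon)$ for every $\epsilon>0$ form a space whose dimension is the number of components of $X_\infty$. The Liouville theorem for subpolynomial growth therefore holds exactly when $X_\infty$ is connected.

The logarithms already occur on the graph $z_3=z_1z_2$. As we will see in section 6, its growth rates are $r^k$ and $r^k(\log r)^2$ for $k=0,1,2,\dots$, and

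$$\dim\mathcal H_k=\tfrac13(k+1)(k+2)(2k+3)-(k+1).\tag{1.8}$$

The three-circles lemma in section 3 and the existence argument in section 6 follow a known pattern; see [Di] and [H]. The main new step is Proposition 4.1, which computes the effect of the necks on each $W_\alpha$ with an error that is summable over dyadic scales.

## 2. Puiseux expansions and the geometry of the cone.

Positive constants $C$ and $c$ may change from line to line. They do not depend on $r$ or on the small parameters $\epsilon,\tau,\sigma<\frac12$. In this section all sets lie over a fixed bounded region of the $x$-space. A subscript $r$ may take the value $\infty$.

**Lemma 2.1.**

**a)** Suppose $|D_\infty(x_0)|\ge\epsilon$. For $r\geq C/\epsilon$, the $m$ sheets of $X_r$ over $|x-x_0|<c\epsilon$ are given by bounded holomorphic maps $z^r(x)$, continuous in $r$, with

$$|z^r-z^\infty|\le C(\epsilon r)^{-c}.\tag{2.1}$$

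**b)** Suppose $|\delta_\infty(\zeta_0)|\ge\epsilon$. For $r\geq C/\epsilon$, the roots $b_i^r$ are bounded holomorphic functions on $|\zeta-\zeta_0|<c\epsilon$, continuous in $r$. For finite $r$ and $i\neq j$,

$$|b_i^r-b_i^\infty|\le C(\epsilon r)^{-c},\qquad \epsilon^Cr^{-q_{ij}}\le|b_i^r-b_j^r|\le\epsilon^{-C}r^{-q_{ij}}.\tag{2.2}$$

The $q_{ij}$ are constant on this ball and belong to a fixed finite set.

**Proof.** Replace $1/r$ by a complex variable $t$. We have $t^pD(x/t)=D_\infty(x)+O(t)$. So the points of $tX$ form an unramified covering of $\{|x-x_0|<c\epsilon,\ 0<|t|<c\epsilon\}$. After the substitution $t=\nu^{m!}$ the sheets are single valued. They are bounded, so they extend holomorphically to $\nu=0$. The Schwarz lemma gives (2.1).

For b), the discriminant of $t^pD(x/t)$ in $w$ is $t^k(\delta_\infty(\zeta)+O(t))$ for some $k\ge0$. As before, the roots become bounded holomorphic functions of $(\zeta,\nu)$, where now $t=\nu^{p!}$. This gives the first inequality of (2.2).

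Write $b_i-b_j=\nu^{k_{ij}}f_{ij}$ with $k_{ij}$ maximal. Then $2\sum_{i<j}k_{ij}=k\,p!$ and $\prod_{i<j}f_{ij}^2=\delta_\infty+O(t)$. The maximum principle in $\nu$ gives $|f_{ij}|\le\epsilon^{-C}$, and the product formula then gives $|f_{ij}|\ge\epsilon^C$. We take $q_{ij}=k_{ij}/p!$. ∎

By (2.2), the annuli (1.2) vary continuously with $\zeta$, $r$ and $R$, and avoid the roots, provided $R\geq\epsilon^{-C}$ and $r\geq R^C$. So the weighted graphs are independent of $r$ and $R$ in this range, and they are locally constant in $\zeta$.

Define

$$G_r=X_\infty\cap\{|x|<4,\ |D_\infty(x)|>r^{-c_0}\},\tag{2.3}$$

which we also regard as a subset of $X_r$. In the coordinates $x$ both metrics dominate the Euclidean one. By (2.1) and Cauchy's estimates, their coefficients differ by at most $\epsilon^{-C}r^{-c}$ where $|D_\infty|\ge\epsilon$. Interior estimates on balls of radius $\epsilon^C$ show that a harmonic function bounded by $1$ has first and second derivatives at most $\epsilon^{-C}$ there.

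We can therefore fix $c_0>0$ so that two things hold on $G_r$. The two metrics agree up to a factor $1+O(r^{-c})$. Also, a function that is harmonic for one of them over $|x|<5$ and bounded by $1$ has Laplacian $O(r^{-c})$ for the other.

Each $X_r$ is a minimal submanifold. Thus $\Delta|z|^2=4n$, and $|\Delta f|\le C|\nabla^2f|$ for any smooth function $f$ on $\mathbb C^N$.

Each coordinate $z_l$ of $z'$ satisfies on $X$ an equation $P_l(x,z_l)=0$, where $P_l$ is monic of degree $m$ in $z_l$ and has total degree $m$. Hence $|P_{l,\infty}|\le C/r$ on $X_r$. Given a nonzero polynomial $\Theta(\zeta)$, which will be fixed in Lemma 2.4, put

$$S_1=\{D_\infty=0,\ P_{l,\infty}=0\text{ for all }l\},\qquad S_2=S_1\cap\{\Theta=0\}.$$

These algebraic sets have dimensions at most $n-1$ and $n-2$.

**Lemma 2.2.**

**a)** The part of $X_r$ within distance $s$ of $S_2$ has volume $O(s^4)$, and the corresponding part of $\mathcal N$ has volume $O(s^2)$. Moreover,

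$$\operatorname{vol}(X_r\cap\{|D_\infty|<s\})\le C(s+r^{-1})^c,\qquad \operatorname{vol}(\mathcal N\cap\{|\Theta|<s\})\le Cs^c.\tag{2.4}$$

**b)** Let $F$ be $D_\infty(x)$ or $r^{-p}D(rx)$. Let $\xi$ equal $0$ where $|F|\le a$, equal $1$ where $|F|\ge b$, and be linear in $\log|F|$ in between. Then

$$\int_{X_r}|\nabla\xi|^2\le \frac C{\log(b/a)}.\tag{2.5}$$

**c)** If $u$ is bounded and harmonic on the part of $X_r$ within distance $s$ of one of its points $z_0$, then

$$u(z_0)^2\le Cs^{-2n}\int_{X_r\cap\{|z-z_0|<s\}}u^2.\tag{2.6}$$

**Proof.** By the theorems of Wirtinger and Bézout, a $k$-dimensional variety of bounded degree has volume $O(s^{2k})$ in any ball of radius $s$. This also applies to $X_\infty$ and $\mathcal N$, which map into fixed varieties with bounded multiplicity. A bounded part of a $k$-dimensional variety is covered by $O(s^{-2k})$ such balls. These facts give the first sentence of a), and show that the $s$-neighborhood of $S_1$ in $X_r$ has volume $O(s^2)$. By the Łojasiewicz inequality, the sets in (2.4) lie within $C(s+r^{-1})^c$ of $S_1$ and within $Cs^c$ of $S_2$ respectively. This proves a).

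The level sets of $F$ in $X_r$ have bounded degree, hence bounded volume. The coarea formula then reduces (2.5) to the same estimate in $\mathbb C$.

Letting $a=b^2\to0$ in (2.5) shows that the hypersurface omitted from $X_r$ has zero capacity. By inserting these cutoffs, we see that a bounded harmonic function satisfies Caccioppoli's inequality

$$\int\psi^2|\nabla u|^2\le4\int u^2|\nabla\psi|^2\tag{2.7}$$

even for test functions $\psi$ that do not vanish near that hypersurface. The usual integrations by parts are valid for the same reason. In particular, the proof of the mean value inequality on minimal submanifolds [MS] applies to the subharmonic function $u^2$, and gives (2.6). ∎

**Lemma 2.3.** The Friedrichs Laplacian of $\Lambda$ has discrete spectrum and bounded eigenfunctions. Its kernel consists of the locally constant functions. Every bounded harmonic function $H$ on $X_\infty\cap B_s$ has an expansion $H=\sum h_\alpha$ with $h_\alpha\in W_\alpha$, which is orthogonal in $L^2(X_\infty\cap B_s)$.

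**Proof.** We argue as in [LT]. The manifold $\Lambda$ has finite volume, bounded mean curvature in $\mathbb C^N$, and dimension $k=2n-1\ge3$. By [MS], $\|f\|_{2k/(k-2)}\le C\|f\|_{W^{1,2}}$ for compactly supported $f$. So $W_0^{1,2}(\Lambda)$ embeds compactly in $L^2$, and Moser iteration shows that the eigenfunctions are bounded.

By (2.5) and Fubini's theorem in the radial variable, bounded $W^{1,2}$ functions on $\Lambda$ belong to $W_0^{1,2}$. This identifies the kernel. By (2.7) it also applies to the restriction of $H$ to almost every sphere $|z|=\rho$.

Testing the equation for $H$ now shows that its coefficient along an eigenfunction satisfies Euler's equation, whose solutions are $\rho^\alpha$ and $\rho^{2-2n-\alpha}$. Boundedness excludes the second solution. ∎

**Lemma 2.4.** There is a nonzero polynomial $\Theta$, divisible by $\delta_\infty$, with the following properties. Suppose $|\Theta(\zeta_0)|\ge\epsilon$, and let $b(\zeta)$ be a root of $D_\infty(\zeta,\cdot)$.

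**a)** Each component of $X_\infty$ over $\{|\zeta-\zeta_0|<c\epsilon,\ 0<|w-b(\zeta)|<\epsilon^C\}$ has coordinates $(\zeta,s)$ with $w=b(\zeta)+s^k$ for some $k\le m$. The position $z(\zeta,s)$ extends holomorphically to $s=0$.

**b)** The point $\Phi(\zeta)=z(\zeta,0)$ is the same for all terminals of a connected component $\Gamma$. If $r^{-c}\le\sigma\le\epsilon^C$, then on the corresponding component of $X_r$ over $|w-b|<\sigma$,

$$|z-\Phi(\zeta)|\le C\sigma^{c}.\tag{2.8}$$

**c)** Suppose $H$ is harmonic and $|H|\le1$ on the part of $X_\infty$ within a fixed distance of $\Phi(\zeta_0)$. Then $H$ extends continuously to $s=0$ near $\zeta_0$, and for $|\zeta-\zeta_0|+|s|\le\epsilon^C$,

$$|H(\zeta,s)-H(\zeta_0,0)|\le\epsilon^{-C}(|\zeta-\zeta_0|+|s|)^c.\tag{2.9}$$

**Proof.** By (2.2) the distinct roots of $D_\infty(\zeta,\cdot)$ are holomorphic and $\epsilon^C$-separated. So the components in a) are coverings of a ball times a punctured disc, and $z$ extends because it is bounded.

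Over $|w-b|<\sigma$ we have $|P_{l,\infty}(\zeta,b,z_l)|\le C\sigma$, both on $X_r$ and on $X_\infty$. Thus $z_l$ is within $C\sigma^{1/m}$ of one of $m$ numbers. For fixed $\zeta$, each component therefore has diameter $O(\sigma^{1/m})$. Comparing $X_r$ with $X_\infty$ over $|w-b|=\sigma/2$ by means of (2.1) gives (2.8) for every terminal of $\Gamma$. Letting $r\to\infty$ and then $\sigma\to0$ shows that the terminals share the same $\Phi$.

For c), write $z(\zeta,s)=z(\zeta,0)+s^iF(\zeta,s)$ with $F(\cdot,0)\not\equiv0$. Here $i\le k$, since $w$ is one of the coordinates of $z$. A nonzero entry $f$ of $F(\cdot,0)$ is an algebraic function. It satisfies a polynomial equation with constant term $a_0(\zeta)\not\equiv0$, so $|f|\ge c|a_0|$ on bounded sets. Up to analytic continuation there are only finitely many terminals. Let $\Theta$ be the product of $\delta_\infty$ and one such $a_0$ for each of them. Then $|F(\zeta_0,0)|\ge c\epsilon$.

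Put $y=(\zeta-\zeta_0,s^i)$. Cauchy's estimates give

$$dz=\big(A+O(\epsilon^{-C}(|\zeta-\zeta_0|+|s|))\big)\,dy,$$

where the columns of the constant matrix $A$ are $\partial_\zeta z(\zeta_0,0)$ and $F(\zeta_0,0)$. The first $n-1$ coordinates of $z$ are $\zeta$, and those of $F$ vanish. Hence $\epsilon^C|y|\le|Ay|\le\epsilon^{-C}|y|$.

On a polydisc of radius $\epsilon^C$ the metric is therefore within a factor of $2$ of $|A\,dy|^2$. This is the metric of the $i$-fold cover of Euclidean $\mathbb C^n$ branched along a hyperplane, which is $i$-bi-Lipschitz to $\mathbb R^{2n}$. The branch locus has zero capacity. So $H$ becomes a bounded weak solution of a divergence form equation whose ellipticity depends only on $n$ and $m$. By the De Giorgi–Nash theorem [GT, Ch. 8], such solutions satisfy interior Hölder estimates that depend only on the dimension and the ellipticity. Rescaling gives (2.9). ∎

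## 3. Comparison with harmonic functions on the cone.

For a function $u$ on $X$, write $\mu(r)^2=r^{-2n}\int_{X\cap B_r}u^2$. If $u$ is harmonic, (2.6) gives

$$c\,\mu(r)\le M(r)\le C\mu(2r).\tag{3.1}$$

**Lemma 3.1.** Let $d>0$ with $d\notin\mathcal A$. There is an $r_0$ such that if $r\ge r_0$ and $u$ is bounded and harmonic on $X^\circ\cap B_{2r}$, then

$$\mu(2r)\le2^d\mu(r)\quad\Longrightarrow\quad\mu(r)\le2^d\mu(r/2).\tag{3.2}$$

**Proof.** Suppose there are counterexamples with $r\to\infty$, and normalize them by $\mu(r)=1$. By (2.6) the functions $u_r$ are uniformly bounded on $B_s$ for each $s<2$. A subsequence converges locally uniformly to a harmonic function $H$ on $X_\infty\cap B_2$.

By (2.4) the $L^2$ norms over $B_1$ and $B_{1/2}$ converge, and Fatou's lemma applies on $B_2$. So

$$\mu_H(1)=1,\qquad\mu_H(2)\le2^d,\qquad\mu_H(\tfrac12)\le2^{-d}.$$

By Lemma 2.3, $\mu_H(s)^2=\sum a_\alpha s^{2\alpha}$ with $a_\alpha\ge0$ and $\sum a_\alpha=1$. It follows that $\sum a_\alpha(4^{\alpha-d}+4^{d-\alpha})\le2$, which is impossible since $d\notin\mathcal A$. ∎

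**Lemma 3.2.** Let $r$ be large, and let $Y,Y'$ be $X_r,X_\infty$ in either order. Suppose $f$ is harmonic on $Y\cap\{|x|<5\}$ and $|f|\le1$. Then there is a harmonic function $f'$ on $Y'\cap\{|x|<4\}$ with $|f'|\le1$ and

$$|f-f'|\le C\,\frac{1+\big|\log|D_\infty|\big|}{\log r}\qquad\text{on }G_r.\tag{3.3}$$

**Proof.** On the boundary $|x|=4$, multiply $f$ by a cutoff that equals $1$ where $|D_\infty|\ge r^{-c_0}$ and vanishes where $|D_\infty|\le\frac12r^{-c_0}$. This gives continuous, compactly supported boundary data on $Y'$. Solve the Dirichlet problem on an exhaustion of $Y'\cap\{|x|<4\}$, with zero data on the rest of the boundary, and pass to a limit $f'$. The boundary $|x|=4$ is smooth, so local barriers show that $f'$ attains the data.

On $G_r$ we have $\Delta_{Y'}(f-f')=O(r^{-c})$. The difference vanishes where $|x|=4$ and is at most $2$ in absolute value where $|D_\infty|=r^{-c_0}$. Since $\log|D_\infty|$ is harmonic and $\Delta|z|^2=4n$, the maximum principle gives

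$$|f-f'|\le\frac{2\log(C/|D_\infty|)}{c_0\log r}+Cr^{-c}(C-|z|^2).$$

This implies (3.3). ∎

By (2.4), $\log|D_\infty|$ is square integrable on bounded parts of $X_\infty$. So the difference in (3.3) has $L^2$ norm $O(1/\log r)$. Also, the complement of $G_r$ in $\{|x|<4\}$ has volume $O(r^{-c})$ in both spaces.

## 4. The contribution of the necks.

Write $Q(f,g)=2\pi\int_{\mathcal N}\mathcal E(f,g)$, where $\mathcal E$ is applied to the limits at the terminals. For $h\in W_\alpha$, the function $h^*=|z|^{2-2n-2\alpha}h$ is harmonic on $X_\infty$.

**Proposition 4.1.** Fix $h\in W_\alpha$ and a smooth function $\chi$ supported in $[\frac18,\frac12]$, and let $g=\chi(|z|)h^*$. Suppose $u$ is harmonic on $X_r\cap\{|x|<5\}$ with $|u|\le1$, and let $H$ be the function on $X_\infty$ given by Lemma 3.2. Then, with $T=\log r$,

$$\int_{G_r}u\,\Delta g=\frac1T\,Q(H,g)+O(T^{-1-c}).\tag{4.1}$$

The integral and the Laplacian are those of $X_\infty$, and the error is uniform in $u$.

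**Proof.** We will turn $g$ into a test function $\Psi$ on $X_r$ and evaluate the identity $\int u\,\Delta\Psi=0$. Three parameters $\epsilon\gg\tau\gg\sigma$ will be chosen in that order. Each is a fixed negative power of $T$. Hence $\log(1/\sigma)=O(\log T)$, and $r^{-c}$ is smaller than any power of $\sigma$.

**Step 1. Removing a neighborhood of $S_2$.** The functions $g$ and $\Delta g$ are bounded, because $h^*$ is homogeneous and $\chi$ is radial. By (2.7), $\nabla g\in L^2$.

Take a smooth function $0\le\xi\le1$ on $\mathbb C^N$ that vanishes within $T^{-2}$ of $S_2$, equals $1$ beyond distance $2T^{-2}$, and satisfies $|\nabla^k\xi|\le CT^{2k}$ for $k\le2$. Let $g_1=\xi g$. By Lemma 2.2a) and the Cauchy–Schwarz inequality,

$$\|\Delta(g-g_1)\|_{L^1}\le CT^{-2}.\tag{4.2}$$

By the Łojasiewicz inequality we can choose $\epsilon$ so that $|D_\infty|+|\Theta|\ge3\epsilon$ on the support of $g_1$.

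**Step 2. Making the function depend only on $\zeta$ near each terminal.** We work in the tubes $|w-b(\zeta)|<4\sigma$ over $\{|\Theta|>\epsilon\}$, using the coordinates of Lemma 2.4. In these tubes $g_1$ vanishes unless $|\Theta|\ge2\epsilon$.

At each terminal, let $\phi(\zeta)$ be the mollification of $g_1(\zeta,0)$ at scale $\tau$. Then $|\phi|\le C$, and the derivatives of $\phi$ of order at most two are $O(\tau^{-2})$. By (2.9), for any fixed $K$ we may choose $\tau$ so that, whenever $\sigma\le\tau^m$,

$$|g_1-\phi|\le\epsilon^K\quad\text{in the tubes.}\tag{4.3}$$

By (2.4) the tubes have volume $O(\sigma^c)$. So for $\sigma$ small enough, the $L^1$ norms of $\Delta g_1$ and $\Delta\phi$ over the tubes are also at most $\epsilon^K$.

Let $\theta$ be a smooth function of $|w-b|/\sigma$ that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Set $g_2=\phi+\theta(g_1-\phi)$ in the tubes, and $g_2=g_1$ elsewhere.

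The level sets of $w-b(\zeta)$ are graphs over $\zeta$ of slope $O(1/\epsilon)$. The coarea formula therefore gives

$$\int|\nabla\theta|^2+|\Delta\theta|\le\epsilon^{-C}.$$

The same bound holds for a similar cutoff $\psi$ that equals $1$ on $\sigma\le|w-b|\le2\sigma$ and is supported in $\sigma/2<|w-b|<4\sigma$. For $f=g_1-\phi$, integration by parts gives

$$\int\psi^2|\nabla f|^2\le4\int f^2|\nabla\psi|^2+2\int\psi^2|f\,\Delta f|\le\epsilon^{2K-C}.$$

Expanding $\Delta((1-\theta)f)$ and taking $K$ large, we obtain

$$\|\Delta(g_1-g_2)\|_{L^1}\le T^{-2}.\tag{4.4}$$

Outside the smaller tubes $|w-b|<\sigma$, the support of $g_2$ lies in $\{|D_\infty|\ge T^{-C}\}$. There the derivatives of $g_2$ of order at most two are $O(T^C)$. We define $\Psi=g_2$ on this part of $X_r$. Changing the metric costs $O(r^{-c})$, so by (4.2) and (4.4),

$$\int_{X_r\setminus\text{smaller tubes}}u\,\Delta\Psi=\int_{G_r}u\,\Delta g+O(T^{-2}).\tag{4.5}$$

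**Step 3. Extension through the necks.** Divide the smaller tubes in $X_r$ into edges and vertices, using (1.2) with $R=\sigma^{-2}$. Extend the terminal values $\phi(\zeta)$ to values $\phi_v(\zeta)$ at all vertices by minimizing (1.4). These are convex combinations of the terminal values with locally constant coefficients, so they satisfy the same bounds.

On the region of a vertex $v$, set $\Psi=\phi_v(\zeta)$. These regions contribute $O(\tau^{-2}\sigma^c)$ to $\int u\,\Delta\Psi$, which is $O(T^{-2})$ for $\sigma$ small.

Now let $e$ be an edge over $A_I$, with outer vertex $v$ and inner vertex $v'$. Use the coordinates $\zeta$ and $y=\log(w-b_I(\zeta))$, with $\operatorname{Im}y$ taken modulo $2\pi k_e$. Let $\kappa_-$ and $\kappa_+$ be translates of a fixed smooth probability density, supported inside the unit intervals at the inner and outer ends of the range of $\operatorname{Re}y$. They differ by a translation of length

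$$\ell=(q_I-q_I')T+O(\log T).$$

Let $F$ vanish near the inner end and satisfy $F''=(\kappa_--\kappa_+)/\ell$. Then $F=1$ near the outer end. Define

$$\Psi=\phi_{v'}(\zeta)+\big(\phi_v(\zeta)-\phi_{v'}(\zeta)\big)F(\operatorname{Re}y).\tag{4.6}$$

The construction does not depend on how the roots are labelled, so $\Psi$ is a globally defined smooth function on $X_r$. It is supported in $B_1$. Near the omitted hypersurface it depends only on $\zeta$, so its gradient and Laplacian are bounded. Hence (2.5) and (2.7) justify the identity

$$\int_{X_r}u\,\Delta\Psi=0.\tag{4.7}$$

To compute the contribution of $e$, let $\omega$ be the Kähler form of $X_r$, and recall that

$$\Delta\Psi\,d\mathrm{vol}=2i\,\partial\bar\partial\Psi\wedge\frac{\omega^{n-1}}{(n-1)!}.$$

Let $\omega_\Phi$ be the form in the variables $\zeta$ induced by $\Phi$. By (2.8) and Cauchy's estimates on a slightly larger annulus, the coefficients of $\omega-\omega_\Phi$ in the coordinates $(\zeta,y)$ are $O(\epsilon^{-C}\sigma^c)$. The second derivatives of $\Psi$ are $O(\tau^{-2})$, and the coordinate volume is $O(T)$. For $\sigma$ small we may therefore replace $\omega$ by $\omega_\Phi$, with total error $O(T^{-2})$.

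Since $\omega_\Phi^{n-1}$ has top degree in $\zeta$, only the derivative $\partial_y\partial_{\bar y}\Psi$ remains. Let $u_e^\pm(\zeta)$ be the averages of $u$ over the two end collars of $e$, with weights $\kappa_\pm$. Integrating in $y$, and using $k_e/\ell=c_e/T+O(T^{-2}\log T)$, we get

$$\int_{\text{smaller tubes}}u\,\Delta\Psi=-\frac{2\pi}T\int_{\mathcal N}\sum_{e=vv'}c_e(\phi_v-\phi_{v'})(u_e^+-u_e^-)+O(T^{-2}\log T).\tag{4.8}$$

**Step 4. Identifying the averages.** On a collar next to a terminal we have $|w-b|\asymp\sigma^2$, so $|D_\infty|\ge T^{-C}$. By (3.3) and (2.9), the average of $u$ there differs from the limit of $H$ at that terminal by $O(T^{-1}\log T)$.

Now let $v$ be any other vertex, and let $I$ be its cluster. Consider the disc of radius $3\sigma^{-2}r^{-q_I}$ about $b_I$. Remove discs of radius $\frac13\sigma^2r^{-q_I}$ about the means of the maximal proper subclusters of $I$ and about the remaining roots in $I$. All collars adjacent to $v$ lie in one connected component of the slice over the resulting region.

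By (2.2), this region is covered by $O(\log T)$ discs, each with radius one tenth of the distance from its center to the roots. If two lifts of these discs meet, the means of $u$ over their doubles differ by at most $CE(\zeta)^{1/2}$, by the planar Poincaré inequality. Here $E(\zeta)$ is the Dirichlet integral of $u$ over the slice of $X_r\cap B_1\cap\{|D_\infty|<r^{-c}\}$ at $\zeta$, which is conformally invariant. Each collar is covered by boundedly many of the lifted discs. By chaining, any two collar averages at $v$ differ by at most

$$C\min\{1,\ (\log T)E(\zeta)^{1/2}\}.\tag{4.9}$$

Apply (2.7) with a logarithmic cutoff that equals $1$ where $|D_\infty|\le r^{-c}$ and $0$ where $|D_\infty|\ge r^{-c/2}$, multiplied by a fixed cutoff between $B_1$ and $B_2$. By the coarea formula, (2.4) and (2.5),

$$\int E(\zeta)\,d\zeta\le\int_{X_r\cap B_1\cap\{|D_\infty|<r^{-c}\}}|\nabla u|^2\le\frac CT.\tag{4.10}$$

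By Cauchy's estimates, the volume of $\mathcal N$ has density at most $C|\Theta|^{-C}$ with respect to $d\zeta$. Split $\mathcal N$ according to whether $|\Theta|<s$. By (2.4) and (4.10), the integral of (4.9) over the relevant part of $\mathcal N$ is at most

$$Cs^c+Cs^{-C}T^{-1/2}\log T.$$

This is $O(T^{-c})$ when $s$ is a suitable small negative power of $T$.

Thus, with error $O(T^{-1-c})$, we may replace the collar averages in (4.8) by a single value at each vertex, equal at each terminal to the limit of $H$. Since the $\phi_v$ minimize (1.4), the sum then becomes $\mathcal E(\phi,H)$.

Finally, (4.3) and Lemma 2.2a) allow us to replace $\phi$ by the limits of $g$ at the terminals. So (4.8) equals $-T^{-1}Q(H,g)+O(T^{-1-c})$. Combining this with (4.5) and (4.7) gives (4.1). ∎

## 5. Proof of Theorem 1.1a).

Let $u\neq0$ be harmonic with polynomial growth, and put $r_j=2^j$. Choose $d\notin\mathcal A$ larger than the order of growth of $u$. Then $\mu(2r_j)\le2^d\mu(r_j)$ for infinitely many $j$, and so for all large $j$ by Lemma 3.1. By (3.1), $M(2r)\le CM(r)$ for large $r$. In this section constants may depend on $u$.

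Apply Lemma 3.2 to a constant multiple of $u_{r_j}$, and let $v_j$ be the resulting harmonic approximation to $u_{r_j}$ on $X_\infty$. Norms without a subscript are taken in $L^2(X_\infty\cap B_1)$. Let $Sv(z)=v(z/2)$, so that $S=2^{-\alpha}$ on $W_\alpha$. Both $v_j$ and $Sv_{j+1}$ approximate $u_{r_j}$. So (3.3) and the doubling property give

$$\|v_j\|\asymp M(r_j),\qquad\|v_j-Sv_{j+1}\|\le\frac Cj\|v_j\|.\tag{5.1}$$

**The power of $r$.** Fix any real $d\notin\mathcal A$, and let $\gamma$ be its distance from $\mathcal A$. Let $a_j$ and $b_j$ be the norms of the parts of $v_j/\|v_j\|$ of degrees below and above $d$. By (5.1),

$$a_{j+1}\|v_{j+1}\|\le2^{d-\gamma}\Big(a_j+\frac Cj\Big)\|v_j\|,\qquad b_{j+1}\|v_{j+1}\|\ge2^{d+\gamma}\Big(b_j-\frac Cj\Big)\|v_j\|.\tag{5.2}$$

We claim that either $b_j=O(1/j)$ or $a_j=O(1/j)$. If the first alternative fails, there are arbitrarily large $j$ with $b_j-C/j\ge2^{-\gamma}b_j$. Put $t_j=a_j/b_j$. Since $1/b_j\le1+t_j$, for such $j$ the inequalities (5.2) give

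$$t_{j+1}\le2^{-\gamma/2}t_j+C/j.\tag{5.3}$$

In particular $t_{j+1}\le\max(t_j,1)$, so $b_{j+1}\ge\min(b_j,\frac12)$ and the same condition holds at $j+1$. Thus (5.3) holds from some point on, and $t_j=O(1/j)$. This proves the claim.

The second alternative forces $\|v_{j+1}\|\ge2^d\|v_j\|$ for large $j$, so the first holds when $d$ is large. Let $\alpha$ be the least element of $\mathcal A$ such that the first alternative holds for $d$ just above $\alpha$. Then the second holds for $d$ just below $\alpha$.

Let $h_j$ be the component of $v_j$ in $W_\alpha$. We have shown that $\|v_j-h_j\|\le C\|v_j\|/j$, and (2.6) then gives

$$\sup_{X_\infty\cap B_{3/4}}|v_j-h_j|\le\frac Cj\|v_j\|.\tag{5.4}$$

**The power of $\log r$.** Fix a smooth function $\chi_0$ that equals $1$ on $[0,\frac18]$ and $0$ on $[\frac14,\infty)$. Define $f_j\in W_\alpha$ by

$$(2\alpha+2n-2)\langle f_j,h\rangle=\int_{G_{r_j}}u_{r_j}\,\Delta\big(\chi_0(|z|)h^*\big),\qquad h\in W_\alpha.\tag{5.5}$$

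Suppose $u_{r_j}$ is replaced by some $h'\in W_\alpha$, and $G_{r_j}$ by $X_\infty$. Integration by parts in the radial variable shows that the right side then equals $(2\alpha+2n-2)\langle h',h\rangle$. Hence, by (3.3) and (5.4),

$$f_j=h_j+O(\|v_j\|/j).\tag{5.6}$$

Let $\chi(\rho)=\chi_0(\rho/2)-\chi_0(\rho)$ and $g=\chi(|z|)h^*$. Rescaling (5.5) for $j+1$ and subtracting gives

$$(2\alpha+2n-2)\langle2^{-\alpha}f_{j+1}-f_j,h\rangle=\int_{G_{r_j}}u_{r_j}\Delta g+O(r_j^{-c}\|v_j\|).$$

By Proposition 4.1, (5.4) and (5.6), the right side is

$$\frac{Q(f_j,g)}{j\log2}+O(j^{-1-c}\|f_j\|).$$

The cone $\mathcal N$ has real dimension $2n-2$, and $\int\chi(\rho)\,d\rho/\rho=\log2$. So homogeneity and (1.5) give

$$Q(f_j,g)=(\log2)(2\alpha+2n-2)\langle L_\alpha f_j,h\rangle.$$

Letting $h$ run over a basis, we see that the vectors $y_j=r_j^{-\alpha}f_j$ satisfy

$$y_{j+1}=\Big(\mathrm{Id}+\frac{L_\alpha}j+R_j\Big)y_j,\qquad\|R_j\|\le Cj^{-1-c}.\tag{5.7}$$

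Here the error has been written as a rank one operator applied to $y_j$, which is nonzero for large $j$.

We now use the discrete Levinson theorem [BL] in the following form. If $L$ is symmetric, with orthonormal eigenvectors $e_i$ and eigenvalues $\lambda_i$, and if $\sum\|R_j\|<\infty$, then for large $j$ the system $y_{j+1}=(\mathrm{Id}+L/j+R_j)y_j$ has a basis of solutions $j^{\lambda_i}(e_i+o(1))$.

It follows that for some eigenvalue $\lambda$ of $L_\alpha$, the vectors $(\log r_j)^{-\lambda}y_j$ converge to a nonzero $h$ with $L_\alpha h=\lambda h$. The first assertion of (1.6) now follows from (5.1), (5.6) and the doubling property.

By (3.3), (5.4) and (5.6), the second assertion holds along the sequence $r_j$ on compact subsets of $X_\infty\cap B_{3/4}$. Since $u_{ar}(z)=u_r(az)$ and $h$ is homogeneous, it holds for all $r\to\infty$ and on all compact subsets. This proves part a).

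## 6. Sharpness of Theorem 1.1a), and an example.

Fix $d>0$ with $d\notin\mathcal A$, and let $V=\bigoplus_{\alpha<d}W_\alpha$. We first show that

$$\dim\mathcal H_d\ge\dim V.\tag{6.1}$$

For large dyadic $r$, apply Lemma 3.2 to a suitably normalized basis of $V$, with $Y=X_\infty$ and $Y'=X_r$. Undo the scaling, and let $V_r$ be the span of the resulting harmonic functions on $X^\circ\cap B_{4r}$.

By (3.3), their normalized Gram matrices on $B_r$ and $B_{2r}$ converge to those of the basis of $V$ on $B_1$ and $B_2$. All degrees in $V$ are less than $d$. So for large $r$ we have $\dim V_r=\dim V$, and every element of $V_r$ satisfies $\mu(2r)\le2^d\mu(r)$.

By Lemma 3.1, there is a fixed dyadic $r_0$ such that every element of $V_r$ satisfies

$$\mu(s)\le(s/r_0)^d\mu(r_0)\qquad\text{for dyadic }s\in[r_0,2r].\tag{6.2}$$

In particular, $\mu(r_0)$ is a Hilbert space norm on $V_r$. Choose an orthonormal basis for it, and let $r\to\infty$. By (6.2) and (2.6), a subsequence of these bases converges locally uniformly on $X^\circ$ to harmonic functions of growth $O(|z|^d)$. The limits are orthonormal by bounded convergence. They are locally bounded, so they extend harmonically across the regular points of $X\cap\{D=0\}$. This proves (6.1).

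Now order lexicographically the pairs $(\alpha,\lambda)$ with $\alpha<d$ and $\lambda$ an eigenvalue of $L_\alpha$. By part a), the spaces $\mathcal H_{\alpha,\lambda}$ form a filtration of $\mathcal H_d$. The limit in (1.6) defines a linear map

$$\mathcal H_{\alpha,\lambda}\longrightarrow\ker(L_\alpha-\lambda)$$

whose kernel is the preceding space of the filtration. The dimensions of the targets add up to $\dim V$. By (6.1), every one of these maps is therefore onto. Since $d$ can be taken arbitrarily large, this proves part b). Adding up the successive quotients gives (1.7), and Theorem 1.1 is proved.

We finish with the surface $z_3=z_1z_2$. In the unitary coordinates

$$\zeta=z_3,\qquad w=\frac{z_1+z_2}{\sqrt2},\qquad z'=\frac{z_1-z_2}{\sqrt2},$$

it is given by $z'^2=w^2-2\zeta$, so we may take $D=w^2-2\zeta$. The cone $X_\infty$ consists of two copies of $\mathbb C^2$, each with the $\zeta$-axis removed. Hence $\mathcal A=\{0,1,2,\dots\}$. The space $W_k$ consists of pairs of homogeneous harmonic polynomials of degree $k$ on $\mathbb R^4$, and has dimension $2(k+1)^2$.

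The roots $\pm\sqrt{2\zeta/r}$ form one cluster, of depth $\frac12$. The graph has two terminals, each joined to a central vertex by an edge of weight $2$. So $\mathcal E(f,f)=(f_1-f_2)^2$, and $\mathcal N$ is the punctured $\zeta$-axis.

The operator $L_k$ vanishes on pairs $(P,P)$. On a pair $(P,-P)$, its Rayleigh quotient is

$$\frac{2\pi}{k+1}\cdot\frac{\int_{S^1}P^2}{\int_{S^3}P^2}.\tag{6.3}$$

The reproducing kernel for spherical harmonics of degree $k$ on $S^3$, restricted to the great circle $S^1$, is

$$\frac{k+1}{2\pi^2}\sum_{j=0}^ke^{i(k-2j)\theta}.$$

So restriction to $S^1$ has rank $k+1$, and the squares of its nonzero singular values all equal $(k+1)/\pi$. By (6.3), $L_k$ has the eigenvalue $2$ with multiplicity $k+1$, and its other eigenvalues are zero. This gives (1.8).

For $k=0$ the exponent can be checked directly. Apart from a positive factor and mixed derivative terms, the Laplacian of this surface is

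$$(1+|z_1|^2)\partial_{z_1}\partial_{\bar z_1}+(1+|z_2|^2)\partial_{z_2}\partial_{\bar z_2}.$$

Let $F(s)=\int_0^st^{-1}\log(1+t)\,dt$, so that $(sF')'=1/(1+s)$. Then $F(|z_1|^2)-F(|z_2|^2)$ is harmonic, and its supremum over $B_r$ is comparable to $(\log r)^2$.
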